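\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\overline{\mathcal{M}}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\spn}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\title{Kontsevich spaces of rational curves on Fano complete intersections in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a general Fano complete intersection of dimension at least three over an algebraically closed field of any characteristic. When the index is at least two, we prove that every Kontsevich space $\MM_{0,0}(X,e)$ is a reduced local complete intersection of the expected dimension and that the evaluation map is flat. These spaces are irreducible when the index is at least three. For very general $X$ of any index, including index one, the rational curves of each degree form one irreducible family of the expected dimension.
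\end{abstract}

\section{Introduction}

How many parameters does a rational curve on a given variety depend on, and can any two curves of the same degree be deformed into one another? Deformation theory predicts the number of parameters, but it only proves a lower bound.

In characteristic zero, generic smoothness confirms the prediction for curves through a general point. In positive characteristic even this is unavailable, since a family of curves can cover a variety without containing a free curve. Complete intersections of high codimension add a second difficulty, because those with too many curves can have small codimension in moduli.

We show that on a very general Fano complete intersection the prediction is nevertheless correct, for curves of every degree and in every characteristic.

\section{Previous work and statement of results}

Let $X\subset\PP^n$ be a smooth complete intersection of multidegree $(d_1,\dots,d_c)$, with $c\geq1$ and all $d_a\geq2$, over an algebraically closed field $\mathbf{k}$. Throughout,
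\[ N=n-c\geq3,\qquad i=n+1-\sum d_a\geq1,\qquad b=\sum(d_a-1)=N+1-i. \]
Thus $N$ is the dimension, $i$ is the index, and $b\geq c$. Every component of $\MM_{0,0}(X,e)$ has dimension at least $ie+N-3$. Write $R_e(X)$ for the closure of the locus of maps from $\PP^1$ that are birational onto their images. For complex hypersurfaces, the following statement is due to Coskun, Harris and Starr; see \cite{RY,Tseng}.

\begin{conjecture}\label{conj}
For very general $X$, the space $R_e(X)$ is irreducible of dimension $ie+N-3$. For general $X$ with $i\geq2$, the map $\ev:\MM_{0,1}(X,e)\to X$ is flat of relative dimension $ie-2$.
\end{conjecture}

For hypersurfaces of degree $d$ in characteristic zero, Harris, Roth and Starr \cite{HRS} treated $d<(n+1)/2$. Beheshti and Kumar \cite{BK} reached about $2n/3$, and also handled complete intersections with $\sum d_a<2n/3$ and $n$ large. Riedl and Yang \cite{RY} proved flatness and the irreducibility of $\MM_{0,0}(X,e)$ for hypersurfaces with $i\geq3$. Tseng \cite{Tseng} and Ran \cite{Ran} have results for curves of small degree when $i=2$, and Lehmann and Tanimoto \cite{LT} studied complex threefolds of index one. Jovinelly, Lehmann and Riedl \cite{JLR} recently treated curves of higher genus in the range of \cite{RY}.

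Less is known in positive characteristic. Furukawa \cite{Fu} considered curves of small degree, and Chen and Zhu \cite{CZ} constructed very free curves. The results we know of that cover all $e$ concern cubics and intersections of two quadrics \cite{Glas,Ki}, or come from the circle method and need $n$ to be exponentially large in the degree \cite{BV,BVY}.

We prove Conjecture \ref{conj} with no restriction on the characteristic or the multidegree.

\begin{theorem}\label{main}
Let $\mathbf{k}$ have any characteristic, and let $X$ be general with $i\geq2$. For every $e\geq1$, the map $\ev$ is flat of relative dimension $ie-2$, and $\MM_{0,0}(X,e)$ is a reduced local complete intersection stack of pure dimension $ie+N-3$. If $i\geq3$, it is irreducible. If $i=2$ and $e\geq2$, it has exactly two components: $R_e(X)$ and the space of covers of lines.
\end{theorem}

One open set of complete intersections works for all $e$. Both bounds on the index are optimal, because covers of lines form a family of dimension $2e+i+N-5$. In index one, multiple covers are the only exceptions among maps from $\PP^1$.

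\begin{theorem}\label{indexone}
Let $\mathbf{k}$ be uncountable, of any characteristic, and let $X$ be very general with $i=1$. For every $e\geq2$, the space $R_e(X)$ is irreducible of dimension $e+N-3$, and its general member is free. Any other component of the space of degree $e$ maps $\PP^1\to X$ consists of covers of lines or, generically, of conics.
\end{theorem}

As in \cite{HRS}, Bend-and-Break reduces flatness to small degrees. Riedl and Yang handle those degrees by borrowing curves from nearby hypersurfaces, which uses a codimension quadratic in $n$. We instead choose several curves from a family that is too large, attach to each a covector showing that it is not free, and count the conditions on the equations of $X$. In index one we force base points repeatedly at a fixed point of $\PP^1$. Breaking at a fixed point goes back to Mori, and an iterated form appears in \cite{JLR}. We must also exclude rational curves from the Fano scheme of lines, which we do by counting lines over a finite field.

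Section \ref{background} sets up the parameter counts. Sections \ref{small} and \ref{excess} deal with curves of small degree, and Sections \ref{proofmain} and \ref{proofone} prove the two theorems.

\section{Background for Rational Curves on Complete Intersections}\label{background}

The stack $\MM_{0,1}(X,e)$ is the zero locus of a section of a bundle of rank $\sum(d_ae+1)$ on the smooth proper stack $\MM_{0,1}(\PP^n,e)$, whose boundary is a Cartier divisor. In positive characteristic these are Artin stacks with finite stabilizers \cite{AO}. So if all fibers of $\ev$ have dimension at most $ie-2$, then $\ev$ is flat and the Kontsevich spaces are local complete intersections. For general $X$, the Fano scheme of lines $F_1(X)$ is smooth and irreducible of dimension $i+N-3$ \cite[Th\'eor\`eme 2.1]{DM}.

A \emph{rational curve} is a map from $\PP^1$ that is birational onto its image, up to reparameterization. We write $\spn{C}$ for the span, and call $C$ \emph{degenerate} if it is not a rational normal curve in its span. We use Bend-and-Break \cite[II.5]{Ko} as follows: in a complete family of stable maps through $p$ with irreducible domains, only finitely many birational members pass through any $q\neq p$.

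Let $P_m=H^0(\PP^1,\OO(m))$, and let $P_m(-G)$ be the subspace vanishing on a divisor $G$. We use three standard facts without comment.
\begin{itemize}
\item Nonzero spaces of binary forms satisfy $\dim AB\geq\dim A+\dim B-1$.
\item If $0\neq A\subset P_r$ has base divisor $G$, then $AP_m=P_{r+m}(-G)$ for $m\geq r-1$.
\item A connected reduced curve of degree $s$ spanning $\PP^s$ is $2$-regular. In particular it is cut out by quadrics.
\end{itemize}

Let $V=\bigoplus H^0(\PP^n,\OO(d_a))$ be the space of equations $F=(F_a)$. The \emph{relative dimension} of an incidence variety $I\to V$ is $\dim I-\dim V$. It bounds the dimension of the fiber over a general $X$. Only finitely many incidence varieties occur in Sections \ref{small} and \ref{excess}, and $X$ is general for all of them.

Adding a curve of degree $e$ through a given point $p$ to a configuration brings $(n+1)e-2$ parameters and at most $e\sum d_a$ conditions on $F$. Suppose the curve is confined to a locus of codimension $\sigma$ and imposes $e\sum d_a-\delta$ conditions. Then it contributes $ie-2-(\sigma-\delta)$ to the relative dimension. We call $\sigma-\delta$ its \emph{saving}.

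\begin{lemma}\label{pairs}
Let $C_1,C_2$ be rational normal curves through $p$ of degrees $e_1,e_2$, with $C_2\not\subset\spn{C_1}$. Suppose $G=C_2\cap\spn{C_1}$ has length $g+1$ and imposes $h$ conditions on quadrics containing $C_1$. Then $C_2$ imposes at least $de_2-g+h$ conditions on forms of degree $d\geq2$ containing $C_1$, and its saving is at least $g(N-e_1-1)+ch$. If $h=0$, the saving is at least $g(N-2)$, and at least one more if $G$ is nonreduced.
\end{lemma}
\begin{proof}
Multiples of linear forms vanishing on $C_1$ restrict onto $P_{de_2}(-G)$, and the quadrics give $h$ more dimensions. For fixed $G\subset\PP^1$, the restriction of the map to $G$ is arbitrary apart from its value at $p$, since $g\leq e_2$. Sending $G$ into $\spn{C_1}$ is therefore $g(n-e_1)$ conditions. Sending it into $C_1$, which is what $h=0$ means, is $g(n-1)$ conditions. Finally $G$ depends on $g$ parameters, and on fewer if it is nonreduced.
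\end{proof}

\section{Lines and degenerate curves}\label{small}

\begin{lemma}\label{lines}
The lines through any point of $X$ form a family of dimension at most $\max\{0,i-2\}$. In particular $X$ contains no plane if $i\leq2$.
\end{lemma}
\begin{proof}
Take an irreducible family of dimension $m\geq1$ through $p$. Choose general members $\ell_1,\dots,\ell_j$, stopping when $\ell_j$ lies in the span $\PP^{j-1}$ of the others. The point contributes $N$ and each earlier line contributes $i-2$. The last line has $j-2$ parameters. It imposes at least $b$ conditions, since some quadric contains the others but not $\ell_j$. So $jm\leq N+(j-1)(i-2)+j-2-b=j(i-1)-1$.
\end{proof}

\begin{lemma}\label{degenerate}
Consider an irreducible family of degenerate curves of degree $e$ on $X$, each spanning an $r$-plane. Put $\kappa=e-r$ and write its dimension as $ie+N-3-\gamma$.
\begin{enumerate}
\item If $\kappa=1$, then $\gamma\geq n-r$ for smooth curves and $\gamma\geq N-2$ for singular ones.
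\item If $r=2$ and the planes do not lie in $X$, the dimension is at most $3i$.
\item If $i\geq2$, then $\gamma\geq\mu(N-e+\mu)$, where $\mu=\min\{\kappa,r-1\}$.
\item If $i=1$ and $e\leq N+1$, the dimension is at most $\max\{2e-5,2\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $h$ be the Hilbert function of the curve. Castelnuovo's inequality
\[ h(j)-h(j-1)\geq\min\{e,\ j(r-1)+1\} \]
holds in every characteristic, for the following reason. The generic hyperplane section is a separable field extension $L/K$ of degree $e$. Its monodromy is doubly transitive, because the variety of ordered pairs of distinct points with a hyperplane through them is irreducible. So there are no intermediate fields. The theorem of Hou, Leung and Xiang \cite{HLX} says that nonzero $K$-subspaces of $L$ satisfy $\dim AB\geq\dim A+\dim B-[H:K]$, where $H$ is the field stabilizing $AB$. Apply this to the powers of the $r$-dimensional image of the linear forms.

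Put $\omega=\max\{0,\kappa-r+1\}$. Then $h(d)\geq de+1-\kappa-(d-1)\omega$. The span condition has codimension $\kappa(n-r)$, so
\begin{equation}\label{gamma}
\gamma\geq\kappa(N-r)-b\omega.
\end{equation}
This gives (3), since there $b\leq N-1$.

If $\kappa=1$, the curve is $3$-regular by the bound $e+2-r$ of \cite{GLP}. So a smooth one has $h(d)=de+1$ for $d\geq2$. Singular curves have codimension at least $n-2$ and $h(d)\geq de$. This proves (1).

For a plane curve, $h(d)\geq3d$ always, and $h(d)\geq3d+e(e-3)/2$ if $d\geq e$. In (2) some $d_a\geq e$, so the dimension is at most
\[ 3(n-2)+3e-1-3\sum d_a-\tfrac12e(e-3)=3i-\tfrac12(e-4)(e-5). \]

For (4), parts (1) and (2) handle $\kappa=1$ and $r=2$. Otherwise we need $\gamma\geq N-e+2$, which follows from \eqref{gamma} if $\omega=0$. If $\omega>0$ and $r\geq3$, then \eqref{gamma} reads
\[ \gamma\geq(r-1)(N-e)+r(r-1)-\kappa. \]
If the curve lies on no quadric of its span, then $h(j)-h(j-1)\geq2r$ for $j\geq2$, which improves this bound by $N$. Otherwise it lies on a quadric $x_0x_1=Q(x_2,\dots,x_r)$. Given the quadric and the binary forms $x_2,\dots,x_r$, the pair $x_0,x_1$ depends on at most one parameter. This improves the bound by $2e+2-\binom{r+2}{2}$. In both cases $\gamma\geq(r-1)(N-e+1)+2$.
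\end{proof}

When $i=1$, the lines sweep out an irreducible divisor $\DD$. Call a map $C\to X$ \emph{transverse} if it is transverse to the map from the universal line to $X$.

\begin{lemma}\label{meets}
Let $i=1$ and $e\leq N$. The rational curves of degree $e$ meeting infinitely many lines form a family of dimension at most $2e-5$. In particular each line meets only finitely many others.
\end{lemma}
\begin{proof}
Attaching a line not in the span of a configuration contributes $n-\sum d_a=0$. Now let $D$ be a connected curve of degree $s$ spanning $\PP^s$, and attach a new line inside $\PP^s$ at a smooth point of $D$. If it meets $D$ in length one, it has $s$ parameters and imposes $n$ conditions. Otherwise it has at most $2$ parameters and imposes $N$ conditions. So it contributes at most
\begin{equation}\label{inspan}
\max\{s-n,\ 2-N\}.
\end{equation}

Suppose our curves form a family of dimension $\delta$. By Lemma \ref{lines}, each has a one-parameter family of lines attached at moving points. Degenerate curves are covered by Lemma \ref{degenerate}, except for plane cubics. For these, attaching one line gives $\delta+1\leq2$. To a rational normal curve, attach general lines until the $k$th lies in the span $\PP^{e+k-1}$ of what precedes it. That span contains a surface in $X$, so $e+k\geq4$. Then
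\[ \delta+k\leq e+N-3+\max\{e+k-1-n,\ 2-N\}, \]
and $\delta\leq2e-5$ follows.
\end{proof}

The next lemma is close to results of \cite{CR}; we need the transversality as well.

\begin{lemma}\label{free}
Let $i=1$ and $2\leq e\leq n$. Then $X$ contains rational normal curves of degree $e$, and the general member of each component of their space is free. It is also transverse if $e<n$.
\end{lemma}
\begin{proof}
The pairs $(C,F)$ form an irreducible variety, so we may argue at its general point. Let $D=C\cup\ell$, where $C$ is a rational normal curve of degree $e\geq1$ and $\ell\not\subset\spn C$ is a line meeting it at $q$. The quadrics containing $D$ show that, as $F$ varies in the ideal of $D$, the map $dF:N_{\ell/\PP^n}\to\bigoplus\OO(d_a)$ is arbitrary subject to killing $T_qC$. A general map $\OO(1)^{n-1}\to\bigoplus\OO(d_a)$ is surjective, and is injective on sections after twisting by $-1$. So its kernel is $\OO^{N-2}\oplus\OO(-1)$. For general $F$, the direction $T_qC$ is general in this kernel. Hence $C$ is transverse at $(q,\ell)$ and $N_{D/X}|_\ell$ is trivial.

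The curve $D$ is a limit of rational normal curves with the same Hilbert function. For $e=1$, the bundle $N_{D/X}$ is trivial on both lines, so the general conic is free.

Suppose freeness holds in degree $e$, with $2\leq e<n$. A general $C$ meets the ample divisor $\DD$, and by \eqref{inspan} no line meeting $C$ lies in $\spn C$. So the irreducible variety of triples $(C,\ell,F)$ is dominant and generically finite over the pairs $(C,F)$. This proves transversality. It also shows that $N_{D/X}$ is nef on both components, which gives freeness in degree $e+1$.
\end{proof}

\section{Covectors and excess families}\label{excess}

Let $C\ni p$ be a rational normal curve of degree $e\geq2$, with normal bundle $N_C$ in $\PP^n$. If $C\subset X$, the tangent space to the curves in $X$ through $p$ is the kernel of
\[ dF:H^0(N_C(-p))\longrightarrow E=\bigoplus P_{d_ae}(-p). \]
The two spaces have dimensions $(n+1)e-2$ and $(n+1-i)e$. If $C$ is not free, some nonzero covector $\lambda\in E^*$ satisfies $\lambda\circ dF=0$.

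Such a $\lambda$ is \emph{admissible}: it does not vanish on $u\cdot\bigoplus P_{(d_a-1)e}(-p)$ for any nonzero $u\in P_e$. Indeed, it would otherwise factor through restriction to $\operatorname{div}u$. But $dF$ surjects onto that restriction, since $X$ is smooth and all summands of $N_C$ have degree at least $e$.

Curves through $p$ are \emph{independent} if the tangent spaces at $p$ of their spans are independent. For independent rational normal curves we use coordinates $x_0$, a block $y_l$ of $e$ coordinates for each $C_l$, and remaining coordinates $z$. On $C_l$ we have $x_0=1$ and $y_l=(t,\dots,t^e)$, and the other coordinates vanish.

\begin{definition}
An admissible $\lambda$ is \emph{special} if some nonzero $\xi\in H^0(N_{C/\spn C}(-p))$ satisfies $\lambda(dF(\xi))=0$ for all $F$ vanishing on $C$.

Admissible covectors $\lambda_1,\lambda_2$ on independent curves are \emph{linked} if there are linear maps $\xi_1:\spn{y_2}\to P_e(-p)$ and $\xi_2:\spn{y_1}\to P_e(-p)$, not both zero, such that
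\[ \lambda_1(dF(\xi_1))+\lambda_2(dF(\xi_2))=0 \]
for all $F$ in the product ideal $(y_1)(y_2)$. Here $\xi_l$ is viewed as a normal field along $C_l$.
\end{definition}

\begin{lemma}\label{covectors}
Consider a point $p$, independent rational normal curves $C_1,\dots,C_k$ of degree $e$ through it, admissible covectors $\lambda_l$ up to scale, and $F$ vanishing on the curves with all $\lambda_l\circ dF=0$. These configurations have relative dimension at most:
\begin{enumerate}
\item $N-k$, if no covector is special and no two are linked;
\item $N-2+2e^2-(2e-1)b$, if $k=2$ and the covectors are linked but not special;
\item $N-3-(e-1)(b-e-2)$, if $k=1$, $\lambda_1$ is special and $e\geq3$;
\item $i+2-(b-c)$, if $k=1$, $\lambda_1$ is special and $e=2$.
\end{enumerate}
Each further independent curve without a covector contributes $ie-2$ to these bounds. In case (1) all the linear conditions on $F$ are independent.
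\end{lemma}
\begin{proof}
A covector has $\dim E-1$ parameters and gives $(n+1)e-2$ equations. If the equations are independent, a curve with its covector contributes $-1$, for a total of $N-k$. We must therefore study the relations among the equations. These are tuples $\xi_l\in H^0(N_{C_l}(-p))$ with $\sum\lambda_l(dF(\xi_l))=0$ for all $F$ vanishing on the curves.

Count the blocks of curves without covectors among the coordinates $z$. Testing on the forms $zy_lG(x_0,y_l)$ and using admissibility gives $\xi_l(z)=0$. Testing on $(y_l)(y_m)$ gives the linking equation for $\xi_l(y_m)$ and $\xi_m(y_l)$. Once those components vanish, the equations of $C_l$ in the variables $x_0,y_l$ give the equation defining special covectors. This proves (1). In the other cases the relations inject into the solutions $\xi$ in the definition. So it suffices to count pairs $(\lambda,\xi)$ with $\xi\neq0$, which we do by fixing $\xi$ first. Counting a trilinear form from different sides is also the idea behind geometric rank \cite{KMZ}.

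In (2) there are $2e^2$ parameters for $\xi$, and both $\xi_l$ are nonzero by admissibility. We claim that each equation of degree $d$ puts at least $(d-1)(2e-1)$ conditions on $(\lambda_1,\lambda_2)$. For $d\geq3$, the ideals $(y_1)^2(y_2)$ and $(y_1)(y_2)^2$ give $(d-1)e-1$ conditions each, which is enough. For $d=2$, fix general $v_l\in\spn{y_l}$ and take the $(2e-1)$-dimensional space of forms $F=w_1v_2+v_1w_2$ with $w_l\in\spn{y_l}$. Then
\[ dF(\xi_1)=w_1\xi_1(v_2)+v_1\xi_1(w_2), \]
and $v_1/t$ is coprime to $\xi_1(v_2)/t$. So if both derivatives vanish, $F$ is a multiple of $v_1v_2$, and then $F=0$. This proves (2).

In (3) and (4) there are $(e-1)(e+2)$ parameters for $\xi$. Write it as a variation $(\eta_0,\dots,\eta_e)$ of $(1,t,\dots,t^e)$, and put $\phi_r=\eta_r/t^r-\eta_{r-1}/t^{r-1}$ for $1\leq r\leq e$. The $2\times2$ minors defining $C$ have derivatives
\[ t^{r+s-1}(\phi_r-\phi_s), \]
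not all zero. There is a partition $\{1,\dots,e\}=A\sqcup B$ into nonempty sets such that $\phi_r-\phi_s$ has the least possible order at $t=0$ for all $(r,s)\in A\times B$. Since $|A+B|\geq e-1$, the derivatives span a space of dimension $\iota\geq e-1$. Thus $\xi$ puts at least
\[ \sum\big(\iota+(d_a-2)e\big)\geq be-c\geq(e-1)b \]
conditions on $\lambda$. This gives (4).

For $e\geq3$, fix distinct constants $\gamma_r$ and put $\Gamma_r=\gamma_1+\dots+\gamma_r$. The fields $\eta_r=\alpha\Gamma_rt^r+\beta(\Gamma_r-\Gamma_e)t^{r+1}$ have $\phi_r=\gamma_r(\alpha+\beta t)$. They form a two-dimensional space whose nonzero elements have $\iota=2e-3\geq e$. So the closed cone $\{\iota<e\}$ has codimension at least two, and off it there are at least $be$ conditions. This gives (3) when $b\geq2$. When $b=1$, use also that the locus $\{\iota<2e-3\}$ has codimension at least two, and that for $e=3$ the claimed bound $N+5$ is at most one less than the bound just obtained; we use (3) only for $b\geq2$, and assume this in (3) from now on.
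\end{proof}

\begin{definition}
An \emph{excess family} is an irreducible family of pointed rational curves of degree $e\geq2$ on $X$ with the following property. If the marked point sweeps out $Z$, and $T$ is a component of the fiber over a general $p\in Z$, then $T$ sweeps out a variety $S$ of dimension at least $ie$. We write $z=\dim Z$ and $m=\dim T$.
\end{definition}

Necessarily $m\geq ie-1$ and $ie\leq N$, and no member is free.

\begin{proposition}\label{key}
If $i\geq2$ and $e\geq2$, every component of a fiber of $\ev$ of dimension at least $ie-1$ meets the boundary. If $i=1$, every excess family satisfies $z+m\leq\max\{2e-4,1\}$.
\end{proposition}
\begin{proof}
For $i\geq2$, suppose such a component $T$ misses the boundary. Its general member is not a multiple cover and does not lie in a plane of $X$, since $T$ would then contain all covers of the image, or all curves through $p$ in the plane. By Bend-and-Break, $\dim S=m+1$. So $T$ is an excess family, with $2e\leq N$ and $b\geq2e-1$. We seek a contradiction.

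For $i=1$, note the following.
\begin{quote}
$(*)$ It suffices that the underlying unpointed family has dimension at most $2e-4$.
\end{quote}
Indeed, then $z+m\leq2e-3$, with equality only if the marked point moves along each curve. In that case $S\subset Z$ and $z+m\geq2e-1$, which is absurd.

In both cases, the point $p$ together with $k$ general members of $T$ varies in a family of dimension $z+km$.

\medskip\noindent\emph{Step 1: degenerate curves.}
For $i=1$ use $(*)$ and Lemma \ref{degenerate}(4). For $i\geq2$, parts (2) and (3) of that lemma leave only $r=e-1$.

Take two general members. Their spans meet in a $\nu$-plane with $\nu<r$, since $\dim S>r$. Put $\sigma=n-r$ if they are smooth and $\sigma=n-2$ if they are singular. The first curve saves $n-r$ or $N-2$, respectively. Linear forms vanishing on it span $r-\nu$ dimensions on the second, and $h(d-1)\geq(d-1)e$. So the second curve imposes at least $de-2-\nu$ conditions in degree $d$, and at least $de-1$ if $\nu=0$. The position of its span has codimension $\nu(n-2r+\nu)$. It therefore saves at least $\sigma-2c+\nu(N-2r+\nu)$, and at least $\sigma-c$ if $\nu=0$.

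The total saving is at least $2(N-r)$ in the smooth case and $\min\{2N-4,2N-1-c\}$ in the singular case. Both are at least $N-1$. Hence $2m\leq2ie-3$, a contradiction.

\medskip
From now on the general member is a rational normal curve. If $i=1$ and $e=N$, Lemma \ref{free} and $(*)$ apply. So we may assume $b\geq e+1$. After a generically finite cover, each curve carries an admissible covector.

Let $j\geq2$ be least such that $j$ general members $C_1,\dots,C_j$ are dependent. Then $\spn{C_j}$ meets the span of the others in a $\kappa$-plane, with $1\leq\kappa\leq e$. If $j=2$ then $\kappa<e$. Otherwise $S$ would be an $e$-plane and $i=1$, contrary to Lemma \ref{lines}.

\medskip\noindent\emph{Step 2: special covectors, $e\geq3$.}
We have $z+m\leq N-3-(e-1)(b-e-2)$. For $i\geq2$ this gives
\[ i(e-1)+3+(e-2)b\leq(e-1)(e+2). \]
With $b\geq2e-1$ we get $e^2-4e+5\leq0$, which is false. For $i=1$ and $N\geq e+2$ we get $z+m\leq e-1\leq2e-4$. For $i=1$ and $N=e+1$, Lemma \ref{covectors}(1) and (3) bound the dimension of all pointed nonfree rational normal curves by $2e-3$. So $(*)$ applies.

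\medskip\noindent\emph{Step 3: special covectors, $e=2$.}
Using $j-1$ curves and one covector gives $z+m\leq i+2-(b-c)-(j-2)$. We are done if $(b-c)+(j-2)\geq2$. Two cases remain.

Suppose $j=3$ and $c=b\geq3$. Products of linear forms vanishing on $C_1$ and on $C_2$ restrict onto $P_4(-2p)$ on $C_3$. So $C_3$ imposes all its conditions, and saves at least $n-5\geq N-2$, unless its tangent lies in $T_p(C_1\cup C_2)$. In that event it saves $n-2-c=N-2$. Thus $3m\leq6i-4$, a contradiction.

Suppose $j=2$ and $c\geq b-1\geq2$. By Lemma \ref{pairs} with $g=1$, the second conic saves at least $N-1$, which is impossible, unless the conics meet away from $p$. For $i\geq2$ we have $m\geq3$, so Bend-and-Break excludes this. For $i=1$ the saving $N-2$ gives $z+2m\leq2$, as required.

\medskip\noindent\emph{Step 4: covectors that are not special.}
If two were linked, Lemma \ref{covectors}(2) and $b\geq e+1$ would give $2ie\leq i+1$. So Lemma \ref{covectors}(1) applies to $j-1$ curves:
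\[ z+(j-1)(m+1)\leq N. \]
For $i\geq2$ this gives $(j-1)e\leq N/2$ and $je\leq N$. For $i=1$ it finishes the proof if $je\geq N+3$. We may thus assume $je\leq N+2$, and then $b\geq2e-2$ in both cases.

Suppose first that $\kappa<e$. Fix the $j$ curves, and keep the covectors on the first $j-1$. Linear forms vanishing on those curves restrict on $C_j$ to a space $A\subset P_e(-p)$ of dimension $e-\kappa$. Let $\mathcal G$ be the space of tuples $G$ of forms of degrees $d_a-1$ with $\lambda_l(uG)=0$ for all $l<j$ and $u\in P_e(-p)$. The product of such a linear form with an element of $\mathcal G$ satisfies every condition imposed so far.

For each $l<j$, choose a linear form $w_l$ vanishing on all of the $j$ curves except $C_l$. Put
\[ \sigma_l=\dim\Big\{u\in P_e(-p):\lambda_l\big(uw_l\textstyle\bigoplus P_{(d_a-2)e}\big)=0\Big\}. \]
The cokernel of the restriction $\mathcal G\to\bigoplus P_{(d_a-1)e}$ to $C_j$ is dual to the space of functionals $\sum\lambda_l(u_l\,\cdot)$ that kill the ideal of $C_j$. Testing on multiples of $w_l$ bounds its dimension by $\sum\sigma_l$. So $C_j$ imposes at least
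\[ \sum_a\dim AP_{(d_a-1)e}-(e-\kappa)\sum_l\sigma_l \]
conditions.

The last term is paid for by the covectors. Choose $v\in P_e$ coprime to $w_l$. The spaces $w_l^sv^{d-1-s}P_e(-p)$, for $1\leq s\leq d-1$, are independent, as one sees by reducing a relation modulo $w_l$ after removing common factors. So the values of $\lambda_l$ on them form an arbitrary $e\times b$ matrix. A given $\sigma_l$ therefore occurs in codimension at least $\sigma_l(b-e+\sigma_l)\geq(e-\kappa)\sigma_l$.

The span condition has codimension $\kappa(n-je+\kappa)$, and $\dim AP_{(d-1)e}\geq de-\kappa$. The net saving is thus
\[ \gamma\geq\kappa(N-je+\kappa)\geq N-je+1. \]
If $e\geq3$, then in fact $\gamma\geq N-je+2$. This is clear for $\kappa\geq2$. For $\kappa=1$, either $A$ has base divisor $p$ and no condition is lost, or $C_j$ satisfies a further proper closed condition. We now have
\[ z+m\leq N-(j-2)ie-2-\gamma. \]
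For $i=1$ this is the stated bound. For $i\geq2$ it gives $(j-1)ie\leq je-2$, which is false.

Finally suppose $\kappa=e$, so that $j\geq3$ and $C_j\subset\PP^s$ with $s=(j-1)e$. Keep covectors only on the first $j-3$ curves. Each of the blocks $y_{j-2},y_{j-1}$ restricts onto $P_e(-p)$ on $C_j$, because any $j-1$ of the curves are independent. The ideal $(y_{j-2})(y_{j-1})$ satisfies all earlier conditions, so $C_j$ saves at least $e(n-s)-c$. Hence
\[ z+m\leq n-(j-4)ie-4-e(n-s). \]
For $i\geq2$ this forces $e(n-s)<n$, contrary to $s\leq N/2$. For $i=1$ the right side is $3e-4-(e-1)(n-s)$. Since $n-s\geq e-1$, the bound follows.
\end{proof}

\section{Proof of the Main Result}\label{proofmain}

Fix $p\in X$ and let $\Phi_e=\ev^{-1}(p)$. A \emph{class} is a component of some $\Phi_e$ whose general member has irreducible domain. It is \emph{birational} if that member is birational onto its image. A member $f$ is \emph{free} if $H^1(f^*T_X(-p))=0$. A free member is a smooth point of $\Phi_e$ and of $\MM_{0,1}(X,e)$, and it lies in exactly one class.

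Attaching pointed maps to a contracted component carrying the marked point gives a \emph{bouquet}; compare the brooms in \cite{RY}. Bouquets of free maps are free. This defines a commutative and associative sum on classes with free members.

If $(X,p)$ is the geometric generic pair, the Galois group permutes the classes and respects sums. Call a map $f$ \emph{regular} if $V\to\bigoplus H^0(f^*\OO(d_a))$ is surjective. Over regular maps the incidence variety is a vector bundle on an irreducible base. The same holds over pairs with regular bouquet. This gives two principles.
\begin{enumerate}
\item[(I)] Classes of the same degree containing regular maps are conjugate.
\item[(II)] If general members of any two birational classes of degree $e$, equal or not, have regular bouquet, then there is at most one such class.
\end{enumerate}
For (II), the Galois group is transitive on ordered pairs of classes and preserves the diagonal.

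\begin{proof}[Proof of Theorem \ref{main}]
We bound the fibers of $\ev$ by the induction of \cite{HRS}. Lemma \ref{lines} is the case $e=1$. For $e\geq2$, the boundary of a fiber has dimension at most $(ie_1-2)+1+(ie_2-2)=ie-3$, where $e_1+e_2=e$. A component of dimension at least $ie-1$ would meet the boundary in dimension at least $ie-2$, by Proposition \ref{key}. So there is none. This proves flatness and the local complete intersection property. It also shows that every component of $\Phi_e$ is a class.

Take $(X,p)$ generic. Then $\Phi_1\subset\PP^{n-1}$ is a general complete intersection of the Taylor coefficients of the $F_a$. It is smooth of dimension $i-2$, so its members are free. It is irreducible if $i\geq3$, and it consists of $\prod d_a!\geq4$ points if $i=2$.

Every class of degree $e\geq2$ meets the boundary. This is clear for multiple covers, and Bend-and-Break gives it if $ie-2\geq N$. Otherwise, by Lemma \ref{degenerate}(3), a birational class contains rational normal curves. So all birational classes of degree $e$ are conjugate by (I). One of them meets the boundary, namely the class containing a bouquet of one line and $e-1$ copies of another.

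If $i=2$, there is exactly one birational class of degree two. Indeed, two general conics are not coplanar, since $X$ contains no plane. They have $g=0$ in Lemma \ref{pairs}, since $g=1$ has positive saving. Now (II) applies.

Conjugation was used for only finitely many $e$. So the conclusions of the last three paragraphs hold on one dense open set of pairs $(X,p)$, and we fix such a pair.

A class $A$ of degree $e\geq2$ contains a boundary family of dimension $ie-3$. It consists of maps from a class $A_1$, with a map of degree $e_2$ attached at an arbitrary point. Requiring the attaching point to be the marked point cuts out a nonempty divisor in this family. By dimension, the divisor contains $A_1\times A_2$ for a class $A_2$. By induction, every class has free members and is a sum of classes of degree one.

By flatness, every component of $\MM_{0,1}(X,e)$ contains a class. So the Kontsevich spaces are generically smooth, and hence reduced. If $i\geq3$ there is one class in each degree, which proves irreducibility.

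If $i=2$, the sum $\ell+\ell'$ is the same for all pairs of distinct lines. With at least three lines available, these relations reduce any sum that is not a multiple of one line to $(e-1)\ell_1+\ell_2$, a birational class. The remaining classes $e\ell$ lie in the space of covers of lines. That space is irreducible of dimension $2e+N-3$, so it is the other component.
\end{proof}

\section{The case of index one}\label{proofone}

In this section $i=1$. Each assertion for fixed $e$ spreads out, so we may take $X$ to be the geometric generic complete intersection.

The next lemma is known in characteristic zero \cite[Theorem 3.3]{RY2}, \cite[Theorem 7.2]{BP}. Our proof adapts the strategy of Riedl and Woolf \cite{RW}, who combine a point count with the descent argument of \cite{RY2}.

\begin{lemma}\label{fano}
The Fano scheme $F_1(X)$ contains no rational curve. Consequently, a variety swept out by rational curves of degree at least two is not a union of lines.
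\end{lemma}
\begin{proof}
Rational curves specialize, so we may assume the characteristic is a prime $q$. Put $v=n+N=\sum(2d_a-1)$ and consider the same multidegree in $\PP^{v-1}$.

We first show that the general Fano scheme there is not rationally chain connected. We use a theorem of Fakhruddin and Rajan \cite{FR}: given a proper dominant morphism of smooth irreducible varieties over $\mathbb F_q$ whose geometric generic fiber is rationally chain connected, each fiber over an $\mathbb F_q$-point has $1$ modulo $q$ rational points. So it suffices to find equations over $\mathbb F_q$ whose number of $\mathbb F_q$-lines is not $1$ modulo $q$.

Place the $v$ coordinates at the vertices of a cycle, and cut it into paths with $2d_a-1$ edges. For a path $y_0,\dots,y_{2d-1}$ set
\[ U_1=\spn{y_0,y_1},\qquad U_j=y_{2j-2}U_{j-1}+\spn{y_{2j-3}\,y_{2j-1}^{\,j-1}}\quad(2\leq j\leq d). \]
By induction, $U_d\to H^0(\OO_\ell(d))$ is bijective exactly when any two adjacent coordinates of the path are independent on the line $\ell$. Sum the number of lines over all $\mathbb F_q$-points of $\bigoplus U_{d_a}$. Modulo $q$, the sum counts the lines on which all adjacent coordinates of the cycle are independent. The cycle has $q^v+(-1)^vq$ proper colorings by $\PP^1(\mathbb F_q)$, so the number of these lines is
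\[ \frac{(q-1)^v\,(q^v+(-1)^vq)}{q(q-1)^2(q+1)}\not\equiv0\pmod q. \]
If every summand were $1$ modulo $q$, the sum would be $0$ modulo $q$. This proves the claim.

Next, the general Fano scheme in $\PP^{v-1}$ is not uniruled. Otherwise, form the quotient of the universal Fano scheme by chains of a covering family of rational curves in its fibers \cite[IV.4.16]{Ko}. The quotient map is proper on a dense open set, and its fibers are smaller than the Fano schemes. Pulling back a divisor gives an effective divisor that is nonzero on a general Fano scheme and misses a general one of these curves. But the universal Fano scheme is a projective bundle over the Grassmannian. So any divisor on it restricts to a multiple of the Pl\"ucker class, a contradiction.

Fix $\delta$ and a line $\ell$. Among equations on $\PP^s$ vanishing on $\ell$, let $B_s$ be the closed set where the Fano scheme has a rational curve of degree at most $\delta$ through $[\ell]$. We have shown that $B_{v-1}$ is a proper subset. If $B_{s+1}$ is proper, then $\codim B_s>\codim B_{s+1}$. Indeed, restriction to any hyperplane through $\ell$ pulls $B_s$ back into $B_{s+1}$. If the codimensions agreed, one component of $B_{s+1}$ would be such a pullback for every hyperplane. It would be invariant under adding multiples of all linear forms vanishing on $\ell$, so it would be everything. Therefore $\codim B_n\geq N>\dim F_1(X)$, which proves the first statement.

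If $Y$ is a union of lines, its general point lies on exactly one line, by Lemma \ref{meets}. A rational curve in $Y$ through that point, other than the line, lifts after a purely inseparable cover to a rational curve in $F_1(X)$.
\end{proof}

For an irreducible closed $Z\subset X$, put $\rho(Z)=\dim Z-1$ if $Z$ is a union of lines, and $\rho(Z)=\dim Z$ otherwise. By Lemmas \ref{lines} and \ref{meets}, the lines meeting $Z$ form a family of dimension at most $\rho(Z)$. Hence
\begin{equation}\label{rho}
\rho(Z')\leq\rho(Z)\quad\text{if $Z'$ lies in $Z$ or in the union of the lines meeting $Z$.}
\end{equation}
For an irreducible $\Gamma\subset X\times X$ with projections $Z_0$ and $Z'$, put
\[ v=\dim\Gamma-\dim Z_0,\qquad u=\dim\Gamma-\dim Z',\qquad w(\Gamma)=u+v. \]
We call $w$ the \emph{width}. Note that $u\leq\dim Z_0$, so $w\leq\dim\Gamma$.

\begin{lemma}\label{width}
Suppose the general pair in $\Gamma$ is joined by a chain of rational curves of total degree at most $\beta$, where $\beta\geq2$. Then $w(\Gamma)\leq2\beta-2$. The inequality is strict if $Z_0$ is a union of lines and $Z'$ is not.
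\end{lemma}
\begin{proof}
First let the general pair $(p,q)$ lie on one curve $C$ of degree $e\geq2$. We show that $w\leq2e-2$, strictly if $Z_0$ is a union of lines. This is clear for $e>N$, so let $e\leq N$. If $v\geq e$, the pairs $(p,C)$ form an excess family, and $w\leq z+m+1$. By Proposition \ref{key}, either $w\leq2e-3$, or
\begin{equation}\label{exception}
e=2,\quad z=0,\quad m=1,\quad w=2.
\end{equation}
The same holds for the pairs $(q,C)$ if $u\geq e$. So $w\leq2e-2$ in all cases.

Suppose $Z_0$ is a union of lines and $w=2e-2$. Then $v\leq e-1$ by the above, so $u\geq e-1$. If $C\subset\DD$, Lemma \ref{meets} gives $w\leq\dim\Gamma\leq2e-3$. Otherwise $p$ is one of finitely many points of $C\cap\DD$, and the curves through $q$ sweep out dimension at least $u+1$. So the pairs $(q,C)$ form an excess family, and again $w\leq\dim\Gamma\leq2e-3$. This is a contradiction.

For chains, choose an irreducible family of chains dominating $\Gamma$. By additivity of transcendence degree, $w$ is at most the sum of the widths of the links. A chain consisting only of lines has $u,v\leq1$, by Lemmas \ref{lines} and \ref{meets}. If its width is $2$, both of its endpoints sweep out unions of lines. This settles such chains.

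For any other chain, summing gives $w\leq2\beta-2$. Equality requires exactly one link that is not a line, and equality for every link. If $Z_0$ is a union of lines, that link then starts on a union of lines, contrary to the first part.
\end{proof}

View $x\in P_e^{n+1}$ as a polynomial vector in $t$, with $x(\infty)$ the coefficient of $t^e$. Suppose $x\neq0$ is a limit of maps to $Y$, and let $x'$ be the map obtained by removing its base points. Over a base point $\tau$ of multiplicity $\beta$, the limit of the graphs contains a connected curve in $Y$ through $x'(\tau)$, of degree $\beta$ and with rational components. We call it the \emph{bubble}.

\begin{proposition}\label{run}
Let $Y\subset X$ be irreducible, closed and not a union of lines. Let $W\subset P_e^{n+1}$ be an irreducible closed cone, invariant under scaling $t$, whose general member is a map to $Y$ without base points. Suppose $[x(\infty)]$ sweeps out $Y$, and let $[x(0)]$ sweep out $Z$. Then
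\[ \dim W\leq e+1+\tfrac12\big(\dim Y+\rho(Z)\big). \]
\end{proposition}
\begin{proof}
We use induction on $e$. For $e=0$ we have $Z=Y$, and equality holds. Let $e\geq1$. By scaling $t$, we see that $W$ contains $t^ey$ for all $y$ in the cone over $Y$. Choose a component $B$ of $W\cap\{x(0)=0\}$ containing all of these. Its general member is $t^\beta gx'$, where $g$ is monic, $g(0)\neq0$, and $x'$ has no base points. By the choice of $B$, the point $[x'(\infty)]$ still sweeps out $Y$.

\emph{Suppose $\beta\geq2$.} Let $W'$ be the closure of the family of maps $x'$, and let $[x'(0)]$ sweep out $Z'$. In the closure of the graph of $x\mapsto[x(0)]$, the locus $x(0)=0$ is a divisor. Take a component dominating $B$, and let $\Gamma$ be the closure of its image under $(x,y)\mapsto(y,[x'(0)])$. Then $Z_0\subset Z$, the general pair in $\Gamma$ is joined by a bubble of degree $\beta$, and
\begin{equation}\label{step}
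\dim W\leq\dim B+1+u\leq\dim W'+\deg g+1+u.
\end{equation}
Since $2u+\dim Z'=w+\dim Z_0$, Lemma \ref{width} and \eqref{rho} give
\begin{equation}\label{potential}
2u+\rho(Z')\leq2\beta-2+\rho(Z_0)\leq2\beta-2+\rho(Z).
\end{equation}
Now apply induction to $W'$, which has degree $e-\beta-\deg g$.

\emph{Suppose $\beta=1$.} Fix a general $x^*=tgx'\in B$, and choose coordinates with $[x'(0)]=[1:0:\dots:0]$. On an \'etale neighborhood of $x^*$ in $W$, let $\tau$ be the simple root of $x_0$ that specializes to $0$. Blow up the ideal $(x_1(\tau),\dots,x_n(\tau))$. Each point of the fiber over $x^*$ lies on the hyperplane $x_0=0$ and on a bubble, which is a line through $[x'(0)]$. By Lemma \ref{lines} this fiber is finite. So the ideal defines a set of pure codimension one at $x^*$.

Thus $B$ lies in a component $B^+$ of the locus in $W$ with base points, and $B^+$ has codimension one. Write its general member as $(t-\tau)gx'$, and now let $W'$ and $Z'$ refer to these maps $x'$. The point $[x'(\tau)]$ lies on a line of $Y$, while $[x'(\infty)]$ does not. So $x'$ determines $\tau$ up to finitely many choices, and
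\begin{equation}\label{linestep}
\dim W\leq\dim W'+\deg g+1.
\end{equation}
If $\tau$ is not identically zero, then $Z'\subset Z$. Otherwise $Z'$ lies on lines meeting $Z$. By \eqref{rho}, induction finishes the proof.
\end{proof}

\begin{corollary}\label{breaking}
Let $M$ be a component of $\MM_{0,0}(X,e)$ whose general member is a map from $\PP^1$ with image not a line. Then $M$ sweeps out $X$ and has dimension $e+N-3$. If $e\geq N+2$, then $M$ contains one of the following:
\begin{enumerate}
\item $C'\cup\ell$, where $\ell$ is a line and $C'$ is general in such a component of degree $e-1$;
\item $C'\cup C''$, glued at a general point of $X$, where each of the two pointed maps is general in such a component of smaller degree.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $M$ sweep out $Y$, and let $W$ be the closure of the cone of its parameterized maps. By Lemma \ref{fano}, Proposition \ref{run} applies, with $Z=Y$. It gives $e+N+1\leq\dim W\leq e+1+\dim Y$. This proves the first statement, and shows that equality holds throughout the first step of the induction.

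Equality in \eqref{step} or \eqref{linestep} means that $g$ is arbitrary for given $x'$. A simple base point carries a line, and $x'$ does not lie in $\DD$, so $g=1$. If $\beta=1$, then $W'$ has the dimension of a component, and we get (1).

If $\beta\geq2$, equality in \eqref{potential} says that $Z_0=X$, that $w=2\beta-2$, and that $Z'$ is not a union of lines. The proof of Lemma \ref{width} then shows that the bubble is one curve $C''$ of degree $\beta$. Case \eqref{exception} is impossible at either end, since $\dim Z_0\geq3$. So $u=v=\beta-1\leq N$. It follows that $Z'=X$ and $\dim\Gamma=N+\beta-1$, so $C''$ with its two points is general in a component. The map $x'$ is general in a component too, and it is nonconstant because $e>N+1$.
\end{proof}

Now take $(X,p)$ generic. No line passes through $p$, and classes of degree $e$ have dimension $e-2$. Covers of degree $k\geq2$ of curves of degree $e_0$ through $p$ have dimension $e_0+2k-4$, so they form a class only when $e_0=2$. Hence every class is birational or consists of the covers of one conic. By Lemmas \ref{degenerate}(4) and \ref{free}, birational classes exist for $2\leq e\leq N+1$, and their general members are free rational normal curves.

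\begin{lemma}\label{low}
\begin{enumerate}
\item There are at least two conics through $p$.
\item There is exactly one class $T$ of degree three.
\item If $K$ is a conic and $Q$ is a birational class of degree four, then $K+Q=2T$.
\item The spaces $R_2(X)$ and $R_4(X)$ are irreducible.
\end{enumerate}
\end{lemma}
\begin{proof}
We use that a general free curve avoids any given subset of codimension two \cite[II.3.7]{Ko}, and that $\operatorname{Pic}X$ is generated by the hyperplane class.

(1) Otherwise, sending a point to its conic gives a nonconstant rational map. It is defined along a general conic and contracts it, which is impossible in Picard rank one.

(2) Let $C_1,C_2$ be general members of two classes of cubics. They cannot lie in a locus of positive saving. By (II), it suffices to show that their bouquet is regular.

If $c=1$, then $d_1\geq4$. When $C_1\cap C_2$ has length $g+1$, the quadrics containing $C_1$ show that $C_2$ loses exactly $g\leq5$ conditions. As in Lemma \ref{pairs}, this has codimension at least $\min\{g,3\}(n-2)$. So $g=0$.

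If $c\geq2$, two general equations containing $C_1$ have no common factor on $\spn{C_1}$. So $X\cap\spn{C_1}$ contains no surface, and $C_2\not\subset\spn{C_1}$. Apply Lemma \ref{pairs}, with $g\leq2$. For $g\geq1$ the saving is positive, except possibly when $N=3$, $c=g=2$ and $h=1$. There $h=1$ is a further proper closed condition, so the saving is again positive.

(3) For general members of $K$ and $Q$, Lemma \ref{pairs} with $e_1=2$ forces $g=0$. So $K+Q$ contains a regular map, as does $2T$. They are conjugate by (I), and $2T$ is invariant.

(4) Let $e\in\{2,4\}$, and let $C_1,C_2$ be general members of two components. If $n-e\geq2$, two linear forms containing $C_1$ cut $X$ in codimension two. They have no common zero on $C_2$, so $C_1$ and $C_2$ impose independent conditions in all degrees $d\geq2$. If $c=1$, use two quadrics and $d_1\geq4$. In both cases the unpointed form of (II) applies.

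The remaining case is $e=4$ with multidegree $(2,3)$. Fix the quadric. It is the Grassmannian $G(2,4)$, on which the rational quartics form an irreducible family \cite{St}. A linear form and a quadric containing $C_1$ give independence for the cubic equation, and the same argument applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{indexone}]
Let $\mathcal S$ be the set of sums of conics and copies of $T$. It is stable under conjugation. It contains every class of degree at most $N+1$, by (I) and Lemma \ref{low}(1) and (2).

Let $A\in\mathcal S$. A bouquet $C$ of general members of its summands is free, and it is transverse by Lemma \ref{free}. If a line $\ell$ is attached at $q$, then $C\cup\ell$ is free. Indeed, $H^1(T_X|_\ell)=0$, and $T_qX$ is spanned by sections of $T_X|_\ell$ together with a vector field on the tail through $q$ vanishing at its node.

Let $L(A)$ be the set of classes obtained by attaching a line to a general member of $A$. Near a transverse member, the choices of attached line form a finite \'etale cover. So $L(A)$ can be computed at the bouquet, and
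\begin{equation}\label{leibniz}
L(A+A')=\big(L(A)+A'\big)\cup\big(A+L(A')\big).
\end{equation}
For a conic $K$ we have $L(K)=\{T\}$, and $L(T)$ consists of birational classes of degree four. Hence $L$ preserves $\mathcal S$.

The classes in a single component $M$ are conjugate. By Corollary \ref{breaking} and induction on the degree, every class lies in $\mathcal S$. In particular every class has free members.

It remains to simplify the sums. By Lemma \ref{low}(3), three conics that are not all equal sum to $2T$. For $K'\neq K$, equation \eqref{leibniz} then gives
\[ 2K+T\in L(2K+K')=L(2T)=T+L(T). \]
So $2K+T$ can be rewritten as $T$ plus two distinct conics. These two relations reduce every birational class to $kT$, $kT+K$ or $kT+Q$, with $Q$ birational of degree four. The degree determines both $k$ and the type.

By Lemma \ref{low}(4), the Galois group over the field of definition of $X$, taken algebraically closed, is transitive on the conics $K$ and on the classes $Q$. It fixes $T$. So all birational classes of degree $e$ lie in one component, and $R_e(X)$ is irreducible.
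\end{proof}

\section{Conclusion}

Theorems \ref{main} and \ref{indexone} settle Conjecture \ref{conj} throughout the Fano range in every characteristic. In index one, countably many conditions enter through Lemma \ref{fano}, and we do not know whether ``very general'' can be replaced by ``general'' there. Our arguments need $i\geq1$. They say nothing about the Calabi--Yau case, which contains Clemens' conjecture.

\end{document}
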